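\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\e}{\mathbb{E}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{A short proof of the Parisi formula for mixed $p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Parisi formula for mixed $p$-spin models with odd as well as even $p$ was
established by Panchenko [\textit{Ann. Probab.} \textbf{42} (2014) 946--958] as a
consequence of his ultrametricity theorem. We give a short proof in which both
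bounds come from one interpolation at a fixed system size. The main step shows
that the overlaps in Guerra's hierarchical scheme concentrate as soon as the
hierarchy is fine. It combines a log-concavity argument of Aronow and Lopatto
with Gaussian integration by parts on two adjacent levels.

\medskip\noindent
\textit{MSC:} 60K35, 82B44.\quad
\textit{Keywords:} spin glasses, free energy, Parisi formula, interpolation.
\end{abstract}

\section{Introduction and main result}

G.~Parisi \cite{Parisi79,Parisi80} predicted that the free energy of the
Sherrington--Kirkpatrick model \cite{SK} converges to the value of a variational
problem. F.~Guerra \cite{Guerra} showed that this value is an upper bound, and
M.~Talagrand \cite{Talagrand} proved the matching lower bound, for mixtures of
even $p$-spin interactions, by studying coupled copies of the system. The
restriction to even $p$ was removed by D.~Panchenko \cite{Panchenko}. His proof
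rests on the Ghirlanda--Guerra identities \cite{GG}, the ultrametricity theorem
\cite{Ultra} and the Aizenman--Sims--Starr scheme \cite{ASS}, together with the
positivity principle, the Dovbysh--Sudakov representation and the Ruelle
cascades. Recently, P.~M.~Aronow and P.~Lopatto \cite{AL} found a different,
quantitative approach to the case $p=2$. Starting from one of their observations,
we prove the general theorem without any of the tools just listed. Besides
Gaussian integration by parts, we need two classical facts: the Brascamp--Lieb
variance inequality and Peano's existence theorem.

For $\sigma\in\Sigma_N=\{-1,+1\}^N$, the mixed $p$-spin Hamiltonian is
\begin{equation}\label{HN}
H_N(\sigma)=\sum_{p\geq1}\frac{\beta_p}{N^{(p-1)/2}}
\sum_{1\leq i_1,\ldots,i_p\leq N} g_{i_1,\ldots,i_p}\,\sigma_{i_1}\cdots\sigma_{i_p},
\end{equation}
with i.i.d.\ standard Gaussian couplings. We only assume that
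$\sum_p p^2\beta_p^2<\infty$. Then $\xi(x)=\sum_{p\geq1}\beta_p^2x^p$ is convex on
$[0,1]$, it satisfies $|\xi''|\leq\xi''(1)<\infty$ on $[-1,1]$, and
$\e H_N(\sigma)H_N(\tau)=N\xi(\sigma\cdot\tau/N)$. The free energy is
\[
F_N=\frac1N\,\e\log\sum_{\sigma\in\Sigma_N}\exp H_N(\sigma).
\]
To define the Parisi functional, take $k\geq1$ and sequences $m$ and $q$ with
\begin{equation}\label{mq}
0\leq m_0\leq\cdots\leq m_k\leq1,\qquad 0=q_0\leq q_1\leq\cdots\leq q_{k+1}=1.
\end{equation}
Let $z_0,\ldots,z_k$ be independent centered Gaussian variables with variances
\begin{equation}\label{u}
u_0(q)=\xi'(q_1),\qquad u_j(q)=\xi'(q_{j+1})-\xi'(q_j)\quad(1\leq j\leq k).
\end{equation}
Writing $\e_l$ for integration over $z_l$, set
\begin{equation}\label{X}
X_{k+1}=\log\ch(z_0+\cdots+z_k),\qquad
X_l=\frac1{m_l}\log\e_l\exp m_lX_{l+1}\quad(0\leq l\leq k),
\end{equation}
where the last expression is read as $\e_lX_{l+1}$ if $m_l=0$. With
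$\theta(x)=x\xi'(x)-\xi(x)$, let
\begin{equation}\label{Pk}
\PP_k(m,q)=\log2+X_0(m,q)-\frac12\sum_{j=1}^k m_j\bigl(\theta(q_{j+1})-\theta(q_j)\bigr).
\end{equation}

\begin{theorem}[The Parisi formula]\label{Th}
The free energy converges, and
\[
\lim_{N\to\infty}F_N=\inf_{k,m,q}\PP_k(m,q).
\]
\end{theorem}

This is Theorem 1 of \cite{Panchenko}. The variance of $z_0$ is printed there as
$\xi'(q_1)-\xi'(0)$, which agrees with \eqref{u} when $\beta_1=0$. When
$\beta_1\neq0$ it has to be read as in \eqref{u}, as the example
$\xi(x)=\beta_1^2x$ shows. Our proof also gives the rate of convergence
$O(N^{-1/6})$; for $p=2$, better rates are proved in \cite{AL}. The model includes
the Gaussian external field $p=1$. A deterministic field is not part of
Theorem~\ref{Th} and, unlike the method of \cite{Panchenko}, our argument does not
cover it, because it breaks the symmetry used in Lemma~\ref{LemEnergy}.

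\section{Proof}

Several ingredients come from earlier work. The hierarchical measure and the
interpolation are Guerra's \cite{Guerra}. The idea of Lemma~\ref{LemEnergy}, to
condition on the spin configuration and combine the Brascamp--Lieb inequality
with gauge symmetry, is taken from \cite{AL}, which also uses the second
derivative bound of Lemma~\ref{LemDer}. In \cite{AL}, the overlaps are controlled
at the minimizer of a finite-volume variational problem, by means of its first and
second order optimality conditions and a decomposition into quantile intervals.
The device of moving by one level in a fine hierarchy, at the price of a martingale
increment, appears in the work \cite{OAI} on diluted models. Choosing the
interpolation path by a differential equation is the adaptive method of Barbier
and Macris \cite{BM}; here it amounts to following a characteristic of Mourrat's
Hamilton--Jacobi equation \cite{Mourrat}.

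Our contribution is Proposition~\ref{PropConc} and its proof. Estimates of this
kind are derived in \cite{Mourrat} from ultrametricity, at selected values of
perturbation parameters. Ours follows from one identity of Ghirlanda--Guerra
type, tested against two functions. It holds along every interpolation path, so
we are free to choose one path for the upper bound and another for the lower bound.

\medskip
\textit{The hierarchical measure.}
Until the last step, we fix $N$, $k$ and a sequence $m$ with $m_0=0$ and $m_k=1$.
Let
\[
w_l=m_l-m_{l-1}\quad(1\leq l\leq k),\qquad w=\max_l w_l,
\]
so that $\sum_l w_l=1$. Collecting equal monomials in \eqref{HN}, we can write
\[
H_N(\sigma)=\sum_{A\subseteq\{1,\ldots,N\}}c_A\,g_A\,\sigma_A,\qquad
\sum_A c_A^2\,\sigma_A\tau_A=N\xi(\sigma\cdot\tau/N),
\]
where $\sigma_A=\prod_{i\in A}\sigma_i$, the $c_A$ are constants and the $g_A$ are
i.i.d.\ standard Gaussian. Let $y_0,\ldots,y_k$ be further independent standard
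Gaussian vectors in $\Reals^N$. For $s\in[0,1]$ and $v\in[0,\infty)^{k+1}$, consider
\[
H(\sigma)=\sqrt s\,H_N(\sigma)+\sum_{j=0}^k\sqrt{v_j}\;y_j\cdot\sigma .
\]
We assign $(g_A)$ to level $0$ and $y_j$ to level $j$. Let $\e_l$ now denote
integration over level $l$, and let $\FF_l$ be generated by the levels strictly
below $l$. With the same convention as in \eqref{X}, define
\begin{equation}\label{Y}
Y_{k+1}=\log\sum_\sigma\exp H(\sigma),\qquad
Y_l=\frac1{m_l}\log\e_l\exp m_lY_{l+1},\qquad \Phi(s,v)=\frac{Y_0}N .
\end{equation}
Thus $Y_l$ is $\FF_l$-measurable and $Y_0$ is a number. When $s=0$, the recursion
splits into $N$ independent copies of the one-spin recursion. Hence
\begin{equation}\label{ends}
\Phi(1,0)=F_N,\qquad \Phi(0,u(q))=\log2+X_0(m,q).
\end{equation}

We now sample the levels $l=0,\ldots,k$ in turn, giving level $l$ the conditional
density $\exp m_l(Y_{l+1}-Y_l)$ with respect to its Gaussian law. We then sample
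$\sigma$ with probability $\exp(H(\sigma)-Y_{k+1})$. Multiplying these factors, the
average with respect to the resulting probability measure is
\begin{equation}\label{avg}
\la f\ra=\e\sum_\sigma f\,\exp\Bigl(H(\sigma)-\sum_{l=1}^k w_lY_l\Bigr).
\end{equation}
The symbols $\Var$ and $\Cov$ refer to this measure, while $\la\cdot\ra_l$ and
$\Var_l$ are conditional on $\FF_l$. By downward induction, each $Y_l$ is a smooth
function of finitely many Gaussian variables, with bounded derivatives of every
positive order. This justifies the differentiations and integrations by parts
below. By dominated convergence, $\Phi$ and the averages that we consider are
continuous in $(s,v)$.

\begin{lemma}\label{LemDer}
Let $V$ be a function of $\sigma$ and of the Gaussian variables, affine in the
latter. Replace $H$ by $H+\lambda V$ in \eqref{Y}, and let dots denote derivatives
at $\lambda=0$. Then, with $m_{k+1}=1$,
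\[
\dot Y_l=\la V\ra_l,\qquad \ddot Y_l\geq m_l\Var_l(V)\qquad(0\leq l\leq k+1).
\]
In particular, each $Y_l$ is a convex function of the Gaussian variables.
\end{lemma}

\begin{proof}
For $l=k+1$, both relations hold with equality. Differentiating \eqref{Y} gives
\[
\dot Y_l=\la\dot Y_{l+1}\ra_l,\qquad
\ddot Y_l=\la\ddot Y_{l+1}\ra_l+m_l\Var_l(\dot Y_{l+1}).
\]
The claims follow by downward induction, since $m_{l+1}\geq m_l$ and
$\Var_l(V)=\la\Var_{l+1}(V)\ra_l+\Var_l(\la V\ra_{l+1})$. Translating the variables
of the levels below $l$ in a fixed direction affects $Y_l$ in the same way as adding
to $H$ a term $\lambda V(\sigma)$. This gives convexity.
\end{proof}

Let $\sigma^l$ be a replica whose law, given $\sigma$ and all the Gaussian
variables, is the conditional law of $\sigma$ given $\FF_l$. Define
\[
M_l=\la\sigma\ra_l,\qquad R_l=\frac{\sigma\cdot\sigma^l}N,\qquad
\rho_l=\frac{\sigma\cdot M_l}N,\qquad
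r_l=\la R_l\ra=\la\rho_l\ra=\frac{\la|M_l|^2\ra}N .
\]
Since $(M_l)$ is a martingale with values in $[-1,1]^N$,
\begin{equation}\label{mart}
0\leq r_0\leq r_1\leq\cdots\leq r_k\leq1,\qquad
r_l-r_{l-1}=\frac1N\la|M_l-M_{l-1}|^2\ra .
\end{equation}

Each Gaussian coordinate $\gamma$ enters $H$ through a single term
$c\,\gamma\,\sigma_A$. If $\gamma$ belongs to level $j$, then
$\partial_\gamma Y_l=0$ for $l\leq j$ and, by Lemma~\ref{LemDer},
$\partial_\gamma Y_l=c\la\sigma_A\ra_l$ for $l>j$. Gaussian integration by parts in
\eqref{avg} therefore gives, for smooth bounded $f$ with bounded derivatives,
\begin{equation}\label{ibp}
\la f\,\gamma\,\sigma_A\ra=\la\sigma_A\,\partial_\gamma f\ra
+c\,\Bigl\la f\Bigl(1-\sum_{l>j}w_l\,\sigma_A\la\sigma_A\ra_l\Bigr)\Bigr\ra .
\end{equation}
Lemma~\ref{LemDer} also gives $\partial Y_0/\partial c=\la\gamma\,\sigma_A\ra$.
Using \eqref{ibp} with $f=1$ and summing over the coordinates, we get, for $s>0$
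and $v_j>0$ respectively,
\begin{equation}\label{der}
\frac{\partial\Phi}{\partial s}=\frac12\Bigl(\xi(1)-\sum_{l=1}^k w_l\la\xi(R_l)\ra\Bigr),
\qquad
\frac{\partial\Phi}{\partial v_j}=\frac12\Bigl(1-\sum_{l>j}w_lr_l\Bigr)\in\Bigl[0,\frac12\Bigr].
\end{equation}

\medskip
\textit{Concentration of the overlaps.}
We use the following case of the Brascamp--Lieb inequality
\cite[Theorem 4.1]{BL}. If a random vector $x\in\Reals^d$ has density proportional
to $\exp(-|x|^2/2-U(x))$, with $U$ smooth and convex, then the variance of
$a\cdot x$ is at most $|a|^2$ for every $a\in\Reals^d$.

\begin{lemma}\label{LemEnergy}
For all $s$, $v$ and $j$, we have $\Var(y_j\cdot\sigma)\leq N$.
\end{lemma}

\begin{proof}
By \eqref{avg}, conditionally on $\sigma$, the vector of all Gaussian variables has
a density of the above form with $U=\sum_l w_lY_l-H(\sigma)$. This function is
convex, by Lemma~\ref{LemDer} and because $H(\sigma)$ is linear in these variables.
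So the conditional variance of $y_j\cdot\sigma$ is at most $|\sigma|^2=N$.

It remains to see that the conditional mean does not depend on $\sigma$. Given
$\tau\in\Sigma_N$, make the substitutions
\[
\sigma_i\mapsto\tau_i\sigma_i,\qquad g_A\mapsto\tau_Ag_A,\qquad
y_{l,i}\mapsto\tau_iy_{l,i}.
\]
They preserve $H(\sigma)$ and the Gaussian law of each level, and they permute the
terms of the sum defining $Y_{k+1}$. Hence they preserve every $Y_l$, and with them
the measure \eqref{avg}. They also preserve $y_j\cdot\sigma$ and act transitively on
$\Sigma_N$, which proves the claim.
\end{proof}

\begin{proposition}\label{PropConc}
If $v_j\geq\delta>0$ for all $j$, then
\[
\sum_{l=1}^k w_l\Var(R_l)\leq 2w+\frac{10k}{\sqrt{N\delta}} .
\]
\end{proposition}

\begin{proof}
Put $e_j=y_j\cdot\sigma/(N\sqrt{v_j})$ and $\eta=2/\sqrt{N\delta}$, and fix
$1\leq l\leq k$. By Lemma~\ref{LemEnergy}, the standard deviation of $e_l-e_{l-1}$
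is at most $\eta$. Let $f$ be a smooth function of $\sigma$ and of the levels
below $l$, with $|f|\leq1$ and bounded derivatives. Summing \eqref{ibp} over the
coordinates of $y_l$, and then over those of $y_{l-1}$, gives
\[
\la fe_l\ra=\Bigl\la f\Bigl(1-\sum_{i>l}w_i\rho_i\Bigr)\Bigr\ra,\qquad
\la fe_{l-1}\ra=D(f)+\Bigl\la f\Bigl(1-\sum_{i\geq l}w_i\rho_i\Bigr)\Bigr\ra,
\]
where
\[
D(f)=\frac{1}{N\sqrt{v_{l-1}}}\,\la\sigma\cdot\nabla f\ra
\]
and $\nabla$ is the gradient in $y_{l-1}$. Subtracting the two identities, with
$f-\la f\ra$ in place of $f$, we obtain
\begin{equation}\label{key}
\bigl|w_l\Cov(f,\rho_l)-D(f)\bigr|=\bigl|\Cov(f,e_l-e_{l-1})\bigr|\leq\eta .
\end{equation}

First take $f=\rho_{l-1}$. This function does not depend on $y_{l-1}$, so $D(f)=0$
and $w_l\Cov(\rho_{l-1},\rho_l)\leq\eta$. By the Cauchy--Schwarz inequality and
\eqref{mart}, $\la(\rho_l-\rho_{l-1})^2\ra\leq r_l-r_{l-1}$. Since
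$\Var(\rho_l)\leq\Var(\rho_l-\rho_{l-1})+2\Cov(\rho_{l-1},\rho_l)$, it follows that
\begin{equation}\label{first}
w_l\Var(\rho_l)\leq w_l(r_l-r_{l-1})+2\eta .
\end{equation}

Next take $f=\rho_l$. For a fixed $a\in\Reals^N$, translating $y_{l-1}$ by
$\lambda a/\sqrt{v_{l-1}}$ adds $\lambda\,a\cdot\sigma$ to $H$. So
Lemma~\ref{LemDer} gives $\dot Y_l=a\cdot M_l$ and
\[
\frac{a\cdot\nabla(a\cdot M_l)}{\sqrt{v_{l-1}}}=\ddot Y_l
\geq m_l\bigl\la(a\cdot\sigma^l-a\cdot M_l)^2\bigr\ra_l .
\]
This holds for every $a$, and $\sigma^l$ is independent of $\sigma$ given $\FF_l$.
We may therefore set $a=\sigma$ and average, which yields
$D(\rho_l)\geq m_l\la(R_l-\rho_l)^2\ra$. As $m_l\geq w_l$, \eqref{key} implies
\begin{equation}\label{second}
w_l\la(R_l-\rho_l)^2\ra\leq w_l\Var(\rho_l)+\eta .
\end{equation}

Finally, $\rho_l$ is the conditional mean of $R_l$ given $\sigma$ and $\FF_l$, so
$\Var(R_l)=\la(R_l-\rho_l)^2\ra+\Var(\rho_l)$. By \eqref{first} and \eqref{second},
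\[
w_l\Var(R_l)\leq2w_l(r_l-r_{l-1})+5\eta .
\]
Sum over $l$ and use $r_k-r_0\leq1$.
\end{proof}

\medskip
\textit{The interpolation.}
Let $\QQ$ be the set of sequences $q$ in \eqref{mq}, and let $\delta=N^{-1/3}$. To a
continuous path $q(\cdot)\colon[0,1]\to\QQ$ we associate the variances
\begin{equation}\label{v}
v_j(t)=\delta+\int_0^t u_j(q(t'))\,dt'\geq\delta ,
\end{equation}
and we write $r_l(t)$ for the value of $r_l$ at the parameters $(1-t,v(t))$. Let
$\bar q\in\QQ$ be any sequence such that
\begin{equation}\label{qbar}
\xi'(\bar q_l)=\int_0^1\xi'(q_l(t))\,dt\qquad(1\leq l\leq k).
\end{equation}
One exists because $\xi'$ is continuous and nondecreasing on $[0,1]$: take for
$\bar q_l$ the smallest solution in $[0,1]$. By the convexity of $\xi$ on $[0,1]$,
\begin{equation}\label{Delta}
\Delta(a,b):=\xi(a)-a\xi'(b)+\theta(b)\geq0\quad\mbox{for }a,b\in[0,1],
\qquad \Delta(a,a)=0 .
\end{equation}

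\begin{proposition}\label{PropSum}
For every such path,
\begin{equation}\label{sumrule}
F_N=\PP_k(m,\bar q)+\frac12\sum_{l=1}^k w_l\int_0^1
\Bigl(\Delta\bigl(\bar q_l,q_l(t)\bigr)-\Delta\bigl(r_l(t),q_l(t)\bigr)\Bigr)dt+\mathcal{E},
\end{equation}
where $|\mathcal{E}|\leq L(w+kN^{-1/3})$ and $L=2+3\xi''(1)$.
\end{proposition}

\begin{proof}
Let $\varphi(t)=\Phi(1-t,v(t))$. We have $v_j(0)=\delta$ and
$v_j(1)=\delta+u_j(\bar q)$. By \eqref{ends} and the bound on
$\partial\Phi/\partial v_j$ in \eqref{der},
\begin{equation}\label{endpoints}
|\varphi(0)-F_N|\leq\frac{(k+1)\delta}2,\qquad
|\varphi(1)-\log2-X_0(m,\bar q)|\leq\frac{(k+1)\delta}2 .
\end{equation}
Since $\sum_{j<l}u_j(q)=\xi'(q_l)$ for $1\leq l\leq k+1$, the formulas \eqref{der}
give, for $t<1$,
\[
\varphi'(t)=\frac12\theta(1)+\frac12\sum_{l=1}^k w_l
\Bigl(\la\xi(R_l)\ra-r_l(t)\,\xi'(q_l(t))\Bigr).
\]
By Taylor's formula, $|\la\xi(R_l)\ra-\xi(r_l)|\leq\xi''(1)\Var(R_l)/2$.
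Proposition~\ref{PropConc} then shows that
\[
\Bigl|\varphi'(t)-\frac12\theta(1)
-\frac12\sum_{l=1}^k w_l\Bigl(\Delta\bigl(r_l(t),q_l(t)\bigr)-\theta(q_l(t))\Bigr)\Bigr|
\leq\frac{\xi''(1)}4\bigl(2w+10kN^{-1/3}\bigr).
\]
Integrate over $t$ and use \eqref{endpoints}. The result takes the form
\eqref{sumrule} in view of the two identities
\begin{gather*}
\int_0^1\theta(q_l(t))\,dt=\theta(\bar q_l)+\int_0^1\Delta\bigl(\bar q_l,q_l(t)\bigr)\,dt,\\
\PP_k(m,\bar q)=\log2+X_0(m,\bar q)-\frac12\theta(1)+\frac12\sum_{l=1}^k w_l\,\theta(\bar q_l).
\end{gather*}
The first follows from \eqref{qbar}, and the second from summation by parts in
\eqref{Pk}.
\end{proof}

\medskip
\textit{Two choices of the path.}
Both $\Delta$ terms in \eqref{sumrule} are nonnegative. For the second one this
uses $r_l(t)\in[0,1]$, and it is the reason why odd $p$ needs no separate
treatment. Either term can be made to vanish.

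For a constant path $q(t)=\bar q=q$, the first term vanishes. Hence
$F_N\leq\PP_k(m,q)+L(w+kN^{-1/3})$ for every $q\in\QQ$.

To remove the second term, let $Q(t,v)=(0,r_1,\ldots,r_k,1)$, where the $r_l$ are
computed at the parameters $(1-t,v)$. By \eqref{mart}, $Q(t,v)\in\QQ$. Consider
the differential equation
\[
v'(t)=u\bigl(Q(t,v(t))\bigr),\qquad v(0)=(\delta,\ldots,\delta).
\]
Its right-hand side is continuous and bounded, with nonnegative coordinates, and
it extends to all $v\in\Reals^{k+1}$ with the same properties if we replace each
$v_j$ by $|v_j|$. By Peano's theorem, an equation with a bounded continuous
right-hand side has a solution on all of $[0,1]$. The coordinates of this solution
are nondecreasing, so they remain at least $\delta$. The path $q(t)=Q(t,v(t))$ is
continuous, satisfies \eqref{v}, and has $q_l(t)=r_l(t)$ for $1\leq l\leq k$. For
this path, \eqref{sumrule} gives $F_N\geq\PP_k(m,\bar q)-L(w+kN^{-1/3})$.

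Together, the two choices prove that, whenever $m_0=0$ and $m_k=1$,
\begin{equation}\label{final}
\Bigl|F_N-\inf_{q\in\QQ}\PP_k(m,q)\Bigr|
\leq L\Bigl(\max_{1\leq l\leq k}(m_l-m_{l-1})+kN^{-1/3}\Bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Th}]
Let $\PP^*$ be the infimum in the theorem. Taking $m_j=j/k$ in \eqref{final} gives
$\liminf_N F_N\geq\PP^*-L/k$ for every $k$, so $\liminf_N F_N\geq\PP^*$.

Conversely, let $k,m,q$ be arbitrary and let $\eps>0$. Replacing $m_0$ by $0$ does
not increase $\PP_k(m,q)$, by Jensen's inequality. We can then insert new levels
after level $0$, by repeating values of $q$ and giving the new levels any exponents
that keep $m$ nondecreasing. A new level has $z_j=0$ and contributes nothing to the
sum in \eqref{Pk}, so the value of the functional is unchanged. In this way we
arrange that the last exponent equals $1$ and that consecutive exponents differ by
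at most $\eps$. Now \eqref{final} gives $\limsup_N F_N\leq\PP_k(m,q)+L\eps$. Hence
$\limsup_N F_N\leq\PP^*$.
\end{proof}

To obtain the rate, take $m_j=j/k$ and compare \eqref{final} with its limit as
$N\to\infty$. This gives $|F_N-\PP^*|\leq L(2/k+kN^{-1/3})$, and the choice
$k=\lceil N^{1/6}\rceil$ yields $|F_N-\PP^*|\leq4LN^{-1/6}$.

\begin{thebibliography}{99}

\bibitem{ASS} Aizenman, M., Sims, R. and Starr, S. L. (2003). Extended variational
principle for the Sherrington--Kirkpatrick spin-glass model. \textit{Phys. Rev. B}
\textbf{68} 214403.

\bibitem{AL} Aronow, P. M. and Lopatto, P. (2026). Quantitative Parisi formulas and
fluctuations in the Sherrington--Kirkpatrick model. arXiv:2609.09103.

\bibitem{BM} Barbier, J. and Macris, N. (2019). The adaptive interpolation method:
a simple scheme to prove replica formulas in Bayesian inference.
\textit{Probab. Theory Related Fields} \textbf{174} 1133--1185.

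\bibitem{BL} Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the
Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log
concave functions, and with an application to the diffusion equation.
\textit{J. Funct. Anal.} \textbf{22} 366--389.

\bibitem{GG} Ghirlanda, S. and Guerra, F. (1998). General properties of overlap
probability distributions in disordered spin systems. Towards Parisi
ultrametricity. \textit{J. Phys. A} \textbf{31} 9149--9155.

\bibitem{Guerra} Guerra, F. (2003). Broken replica symmetry bounds in the mean
field spin glass model. \textit{Comm. Math. Phys.} \textbf{233} 1--12.

\bibitem{Mourrat} Mourrat, J.-C. (2021). Nonconvex interactions in mean-field spin
glass models. \textit{Probab. Math. Phys.} \textbf{2} 281--339.

\bibitem{OAI} OpenAI (2026). The M\'ezard--Parisi formula for diluted spin glasses.
Preprint, \texttt{github.com/openai/math}.

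\bibitem{Ultra} Panchenko, D. (2013). The Parisi ultrametricity conjecture.
\textit{Ann. of Math.} (2) \textbf{177} 383--393.

\bibitem{Panchenko} Panchenko, D. (2014). The Parisi formula for mixed $p$-spin
models. \textit{Ann. Probab.} \textbf{42} 946--958.

\bibitem{Parisi79} Parisi, G. (1979). Infinite number of order parameters for
spin-glasses. \textit{Phys. Rev. Lett.} \textbf{43} 1754--1756.

\bibitem{Parisi80} Parisi, G. (1980). A sequence of approximated solutions to the
S-K model for spin glasses. \textit{J. Phys. A} \textbf{13} L115--L121.

\bibitem{SK} Sherrington, D. and Kirkpatrick, S. (1975). Solvable model of a
spin-glass. \textit{Phys. Rev. Lett.} \textbf{35} 1792--1796.

\bibitem{Talagrand} Talagrand, M. (2006). The Parisi formula.
\textit{Ann. of Math.} (2) \textbf{163} 221--263.

\end{thebibliography}

\end{document}
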